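# Asymptotic completeness for three-body dispersive systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove asymptotic completeness for three quantum particles with general real analytic dispersion relations on $\mathbb R^d$ or $\mathbb Z^d$, $d\ge2$, with rapidly decaying interactions of any strength. Nothing is assumed about the spectra of the two-body subsystems. The theorem covers relativistic kinetic energies and three magnons in the Heisenberg ferromagnet. We also show that, in this generality, completeness is false for three particles in dimension one and for six particles in every dimension.

## 1. Introduction

### 1.1 Results

Let $(\mathbb X,\Gamma)$ be $(\mathbb R^d,\mathbb R^d)$ or $(\mathbb Z^d,\mathbb T^d)$. On $L^2(\mathbb X^3)$ consider
$$H=H_0+V_1+V_2+V_3+W,\qquad H_0=\omega(p)=\sum_{j=1}^3\omega_j(p_j),\qquad H_a=H_0+V_a .$$
Here $V_a$ is the interaction of the pair $\{b,c\}$ not containing $a$, and $W$ is a three-body term. All interactions are bounded, self-adjoint and translation invariant.

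The fibre $H(K)$ at total momentum $K$ acts on $L^2(\Gamma_K)$, where $\Gamma_K=\{p_1+p_2+p_3=K\}\cong\Gamma^2$. We write $x=i\nabla_p\in\mathbb X^2$ for the relative configuration. The pair Hamiltonian at pair momentum $P$ is
$$H^a(P)=\omega_b(k)+\omega_c(P-k)+V^a(P)\quad\text{on }L^2(\Gamma,dk),$$
and $y_a=x_b-x_c=i\nabla_k$ is the relative position of the pair. We assume:

**(A1)** Each $\omega_j$ is real analytic, and $\nabla\omega_j$ takes each value at most countably often. If $\Gamma=\mathbb R^d$, then $\omega_j\to+\infty$ at infinity and $|\partial^\alpha\omega_j|\le C_\alpha(1+|\omega_j|)$ for all $\alpha$.

**(A2)** For every $n$, the map $P\mapsto\langle y_a\rangle^nV^a(P)\langle y_a\rangle^n$ is smooth in norm and bounded with all derivatives, and each $\langle x\rangle^nW(K)\langle x\rangle^n$ is bounded.

Let $P_a$ be the direct integral of the pure point projections of the $H^a(P)$, acting trivially on particle $a$. Let $\mathcal H_{\rm bd}=\int^\oplus\mathcal H_{\rm pp}(H(K))\,dK$.

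**Theorem 1.** *Let $d\ge2$ and assume (A1), (A2). The wave operators*
$$\Omega_0^\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}e^{-itH_0},\qquad \Omega_a^\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}e^{-itH_a}P_a$$
*exist, and*
$$L^2(\mathbb X^3)=\mathcal H_{\rm bd}\oplus\operatorname{Ran}\Omega_0^\pm\oplus\operatorname{Ran}\Omega_1^\pm\oplus\operatorname{Ran}\Omega_2^\pm\oplus\operatorname{Ran}\Omega_3^\pm .$$
*For almost every $K$, $H(K)$ has no singular continuous spectrum, and outside a closed countable set its eigenvalues have finite multiplicity and no accumulation point.*

Condition (A1) allows $\sqrt{p^2+m_j^2}$ with $m_j>0$, the powers $|p|^{2n}$, and lattice Laplacians with masses of either sign. Condition (A2) allows every bounded, rapidly decaying pair potential, and every finite-range lattice interaction.

The three-magnon sector of the spin-$\frac12$ Heisenberg ferromagnet is a special case. Take nearest-neighbour hopping, and let $V_a$ cancel the hops into and out of $\{y_a=0\}$ and add a nearest-neighbour potential. Then restrict to the invariant subspace of symmetric functions vanishing where two particles coincide.

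For a partition $\mathcal C$ of the particles, let $H_{\mathcal C}$ be $H$ without the interactions that link different clusters.

**Theorem 2.** *In each case below there is a lattice Hamiltonian, with dispersions satisfying (A1) and translation-invariant finite-range interactions, for which completeness fails:*

*(a) three particles on $\mathbb Z$, with pair interactions;*

*(b) six particles on $\mathbb Z^d$, for any $d$, with two- and four-body interactions.*

*More precisely, there is $0\ne\psi\perp\mathcal H_{\rm bd}$ such that $e^{itH_{\mathcal C}}e^{-itH}\psi\to0$ weakly as $t\to\pm\infty$, for every partition $\mathcal C$ into at least two clusters.*

### 1.2 Previous work

For quadratic dispersions, completeness is known for any number of particles [SS, Gr, De2]. Those proofs rely on the Galilean structure. For other dispersions the two-body problem is well understood; see [GS] for two magnons. The problem beyond two bodies is recorded as open in [BDN, §7.2]. It is the stated motivation of Engelmann, Møller and Rasmussen [EMR], who proved that the two-body point spectrum is semi-analytic away from thresholds and left its behaviour at thresholds open.

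Dereziński [De1] and Gérard [Ge] proved Mourre estimates under structural or regularity assumptions. Other results concern weak coupling on the lattice [MM], constant magnetic fields [GL], charge transfer models [Zi], and a model with a massless particle at negative energies [BS].

The strongest completeness theorem I know is that of Soffer and Wu [SW], for three particles in $\mathbb R^3$ with potentials $O(|y|^{-5})$. Among other hypotheses, they assume that:

- no two-body threshold is an eigenvalue or a resonance, for any pair momentum;
- embedded eigenvalues occur only on finitely many hypersurfaces of pair momenta;
- the subsystems obey $t^{-3/2}$ local decay estimates.

These hypotheses already exclude a pair whose bound state reaches the continuum as its momentum varies. Theorem 1 has no implicit hypotheses, and it includes the lattice and $d=2$. It does require faster decay and smoother dispersions than [SW]. I do not treat decay $|y|^{-1-\epsilon}$, or four and five particles. The interactions in Theorem 2 are not multiplication operators.

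### 1.3 Method

The wave scattered by a pair has small generalized angular momentum, whatever resonances the pair has. The angular momenta of two different pairs satisfy Hörmander's bracket condition [Hö] (§2). This gives an uncertainty principle: far from the origin, a wave scattered by one pair is hardly scattered by another (§5).

We also show that the velocities of two-body bound states form a rectifiable set, including at thresholds (§3). This gives a Mourre estimate for $H_a$, in the spirit of [GN, EMR] (§4). We finish with the incoming/outgoing argument of Enss [En] (§§6–7).

We use standard Mourre theory [ABG] and semiclassical calculus [Zw] freely.

## 2. A bracket condition

Call a set *thin* if it is covered by countably many Lipschitz images of subsets of $\mathbb R^d$. If $S\subset\mathbb R\times\Gamma$ is thin, the area formula shows that $\{E:(E,K)\in S\}$ is countable for almost every $K$.

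We use the following standard fact, which follows by induction on dimension.

**(S)** The common zero set of any family of real analytic functions is a countable union of analytic submanifolds. These can be chosen so that a given analytic map has constant rank on each.

By (S) and (A1), $\det\omega_j''\not\equiv0$, and $\Gamma$ is a countable union of sets on which $\nabla\omega_j$ is injective with Lipschitz inverse.

Write $u_j=\nabla\omega_j(p_j)$. Given $a$, use coordinates $(q,k)=(p_a,p_b)$ on $\Gamma_K$, and let $w_a=\nabla_k\omega=u_b-u_c$. The *$a$-fields* are
$$w_{a,i}\,\partial_{k_j}-w_{a,j}\,\partial_{k_i},\qquad 1\le i<j\le d .$$
They are divergence free and annihilate $\omega$ and $p_a$.

**Lemma 3.** *For $(E,K)$ outside a thin set and $a\ne b$, the $a$-fields, the $b$-fields and their iterated brackets span a space of dimension $2d-1$ at each point of $\{p\in\Gamma_K:\omega(p)=E\}$.*

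At such a point $\nabla\omega\neq0$, since otherwise all the fields vanish. The span is therefore $(\nabla\omega)^\perp$.

*Proof.* Take $a=1$, $b=2$ and coordinates $(p_1,p_2)$, with $w_1=u_2-u_3$ and $w_2=u_1-u_3$. Regard the fields as fields on $\Gamma^3$, tangent to the fibres of $\Phi=(\omega,p_1+p_2+p_3)$.

Let $Z$ be the set where the span has dimension less than $2d-1$. It is invariant under the flows, because a Lie algebra of analytic vector fields has constant rank on its orbits [Na]. We show that $\Phi(Z)$ is thin.

Points with $w_1=w_2=0$ are critical for $\Phi$, so their image is thin by (S). If $w_1\ne0=w_2$, some 1-field moves $p_3$ while fixing $p_1$. By (A1), its integral curve contains nearby points with $w_2\ne0$. By symmetry it suffices to treat $Z'=Z\cap\{w_1\ne0,\ w_2\neq0\}$.

On $Z'$ the fields span $w_2^\perp\times w_1^\perp$, of dimension $2d-2$, so all brackets lie in this space. Let $(X,0)$ be a 2-field and $(0,X')$ a 1-field. The first component of their bracket is $\pm\partial_{X'}X$, so $w_2\cdot\partial_{X'}X=0$ on $Z'$. Differentiating $w_2\cdot X\equiv0$ now gives $\omega_3''(X',X)=0$. Thus
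$$\omega_3''(p_3)\,w_2^\perp\subset\mathbb R\,w_1\quad\text{on }Z'.\tag{1}$$

*Case $d\ge3$.* Through a point of $Z'$, the 2-fields have an integral manifold of dimension $d-1\ge2$. It lies in $Z'$, and $p_3$ is injective on it. By (1), $u_3$ has rank at most one there, so it is constant on a curve. This contradicts (A1). Hence $Z'$ is empty.

*Case $d=2$.* Let $Y$ be the 2-field. By (1), along its integral curves in $Z'$ the point $u_3$ moves on a line through the fixed point $u_2$. So the analytic function $\Delta(p_1,p_3)=\det(Yu_3,Y^2u_3)$ vanishes on $Z'$.

We claim that $\Delta\not\equiv0$. By (A1), some small sphere around a minimizer of $\omega_j$ contains no minimizer. So for small $u$, the function $\omega_j(p)-u\cdot p$ has a local minimum $p_j^0$. By Sard's theorem we can choose $u$ so that $\omega_1''(p_1^0)$ and $\omega_3''(p_3^0)$ are positive definite. At pair momentum $p_1^0+p_3^0$, the field $Y$ then has small closed orbits, which $u_3$ maps to closed regular curves. Their curvature cannot vanish identically. This proves the claim.

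Suppose $\Phi(Z')$ is not thin. By (S), $Z'$ contains a 3-manifold on which $\Phi$ is a local diffeomorphism. Flowing it out by the two fields gives a 5-manifold $Z''\subset Z'$. Its projection to $(p_1,p_3)$ lies in the null set $\{\Delta=0\}$, so has rank at most 3. Hence both $p_2$-directions are tangent to $Z''$. By symmetry so are both $p_1$-directions.

Locally, therefore, $Z''=U_1\times U_2\times C$, with $U_j$ open and $C$ a curve. For fixed $p_3\in C$, the vectors $w_1,w_2$ range independently over sets with interior. So (1) forces $\omega_3''=0$ on $C$. Then $u_3$ is constant on $C$, contradicting (A1). ∎

## 3. Velocities of a pair, including thresholds

For $m=(\lambda,P)$ put $f_m(k)=\omega_b(k)+\omega_c(P-k)-\lambda$. Let $\mathcal V_a(m)\subset\mathbb R^d$ be the affine hull of all vectors of the following two kinds:

- $\langle\phi,\nabla_PH^a(P)\phi\rangle$, where $H^a(P)\phi=\lambda\phi$ and $\|\phi\|=1$;
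- $\nabla\omega_c(P-k)$, where $f_m(k)=0$ and $\nabla_kf_m(k)=0$.

**Lemma 4.** *The set $\{(m,u):u\in\mathcal V_a(m)\}$ is thin.*

*Proof.* We prove this with $m$ restricted to an analytic submanifold $M$, by induction on $\dim M$. For a point it is trivial. Let $M$ be connected with $\dim M\ge1$; we may work locally on $M$. Since $\nabla\omega_c(\Gamma)$ has interior, $f_m(k)$ does not vanish identically on $M\times\Gamma$. Its zeros lie in a bounded set of $k$.

*Step 1: trivializing the zero set.* We use Hironaka's theorem in the form [BM, Theorem 1.10 and the sentence following it]. It gives a proper surjective analytic map $\pi$ from a manifold onto $M\times\Gamma$, which is a diffeomorphism over $\{f_m(k)\ne0\}$. In suitable local coordinates, the pullback of $f_m(k)$ and the Jacobian of $\pi$ are both monomials times nonvanishing functions.

Stratify the zero set $D$ of the pullback by the number of branches through a point. By (S), the critical values of the projections of these strata to $M$ lie in countably many submanifolds of lower dimension. The induction hypothesis handles those. The remaining values form an open set, by properness.

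Near such a value, lift the coordinate fields of $M$ to smooth fields tangent to all branches of $D$. Local lifts exist because the projection is a submersion on each stratum, and we patch them by a partition of unity. For large $k$ we use the trivial lifts.

After shrinking $M$, the flows identify all fibres with one $d$-manifold $N$. We obtain smooth surjections $\pi_m:N\to\Gamma$, which are diffeomorphisms off null sets, with
$$f_m\circ\pi_m=e_m f,\qquad \pi_m^*\,dk=j_m\,d\nu .\tag{2}$$
Here $\pi_m,e_m,j_m$ are jointly smooth, and $e_m,j_m>0$. Locally, $f$ and the density of $\nu$ are, up to sign, monomials times nonvanishing functions. If $\Gamma=\mathbb R^d$, then $\pi_m$ is the identity outside a compact set.

*Step 2: Lipschitz eigenvectors.* For large $n$ let
$$\mathcal B=\{F\in H^n(N):F/f\in L^2(\nu)\}.$$
Locally the condition reads $\int|F|^2\prod|z_i|^{-s_i}dz<\infty$. Let $r_i\geq 0$ be the least integer with $2r_i-s_i>-1$. By Fubini's theorem and Taylor's formula, the condition holds exactly when $F$ vanishes to order $r_i$ on each hyperplane $z_i=0$. In that case $|F|\le C\|F\|_{C^{|r|}}|z^r|$.

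Thus $\mathcal B$ is closed in $H^n$. The map $F\mapsto F/f$ is compact from $\mathcal B$ to $L^2(\nu)$, by Sobolev embedding and because $1/f\to0$ at infinity.

The operator $S_m=e_m^{-1}\pi_m^*V^a(P)(\pi_m^*)^{-1}:L^2(\nu)\to H^n(N)$ is Lipschitz in $m$. Indeed, for large $n'$, the map $\pi_m^*:H^{n'}\to H^n$ is Lipschitz in $m$. So is $(\pi_m^*)^{-1}:L^2(\nu)\to H^{-n'}$, by duality and (2). So is $V^a(P):H^{-n'}\to H^{n'}$, by (A2).

The substitution $\phi\circ\pi_m=F/f$ identifies $\ker(H^a(P)-\lambda)$ with the kernel of
$$T_m:\mathcal B\to H^n(N),\qquad T_mF=F+S_m(F/f).$$
This is a compact perturbation of an isometry, so it has closed range and finite-dimensional kernel.

Fix $m_1$. For $m$ near $m_1$, $T_m$ is uniformly bounded below on $(\ker T_{m_1})^\perp$. Consider those $m$ with $\dim\ker T_m=\dim\ker T_{m_1}$. For them, a basis of $\ker T_{m_1}$ is the orthogonal projection of a unique basis $F_i(m)$ of $\ker T_m$, and
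$$\|F_i(m)-F_i(m')\|\lesssim\|(T_m-T_{m'})F_i(m')\|\lesssim|m-m'|.$$

So $M$ is a countable union of sets $S$ on which the eigenspace has a basis $\phi_i(m)$ with $F_i(m)$ Lipschitz. By (2), the $\phi_i(m)$ are continuous in $L^2$, locally bounded in the graph norm, and Lipschitz in $H^{-n'}$. Moreover $\langle\phi_i,\phi_j\rangle$ and $\langle\phi_i,\nabla_PH^a\phi_j\rangle$ are Lipschitz on $S$.

*Step 3: counting dimensions.* Let $\mathcal N(m)$ be the span of the conormal space of $M$ at $m$ and the covectors
$$\langle\phi,\nabla_PH^a\phi\rangle\cdot dP-\|\phi\|^2d\lambda,\qquad\phi\in\ker(H^a(P)-\lambda).$$
After subdividing $S$, the space $\mathcal N(m)$ has a Lipschitz basis of $r$ elements.

If $k=\pi_m(z)$ is a critical zero of $f_m$, differentiate $f_{m'}(\pi_{m'}z)=0$ along $M$. This shows that $\nabla\omega_c(P-k)\cdot dP-d\lambda$ is conormal to $M$. Hence
$$u\in\mathcal V_a(m)\ \Longrightarrow\ u\cdot dP-d\lambda\in\mathcal N(m).\tag{3}$$

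For $m,m'\in S$ we have
$$\langle\phi_i(m'),(H^a(P')-\lambda'-H^a(P)+\lambda)\phi_j(m)\rangle=0 .$$
It follows that $\alpha(m'-m)=o(|m'-m|)$ as $m,m'\to m_1$ in $S$, for every $\alpha\in\mathcal N(m_1)$. So near $m_1$, the set $S$ lies in a Lipschitz graph of dimension $d+1-r$. The right side of (3) leaves at most $r-1$ parameters for $u$, with Lipschitz dependence on $m$. The total is $d$. ∎

Call $(E,K)$ *regular* if the conclusion of Lemma 3 holds and
$$\nabla\omega_a(q)\notin\mathcal V_a(E-\omega_a(q),K-q)\quad\text{for all }a,q .\tag{4}$$
Since $\nabla\omega_a$ has countably many Lipschitz inverse branches, Lemmas 3 and 4 show that the non-regular set is thin. **So for almost every $K$, all but countably many $E$ are regular.**

## 4. Propagation under $H_a$

In §§4–6 we fix a regular $(E,K)$ and work in the fibre $K$, which we drop from the notation.

### 4.1 Reduction to bounded operators

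Partition $\mathbb X^2$ into unit cubes. Let $\mathcal A$ be the algebra of operators whose blocks between two cubes decay faster than any power of their distance. Equivalently, all iterated commutators with $x$ are bounded.

Let $\mathcal I_a$ consist of the $T\in\mathcal A$ for which all $\langle y_a\rangle^nT$ are bounded. Define $\mathcal I$ likewise with $\langle x\rangle$. These are two-sided $*$-ideals. For $a\ne b$ we have $|x|\lesssim|y_a|+|y_b|$, so $\mathcal I_a\mathcal I_b\subset\mathcal I$.

By (A1) and (A2), the resolvents $R,R_a,R_0$ of $H,H_a,H_0$ lie in $\mathcal A$, with seminorms locally polynomial in $|\operatorname{Im}z|^{-1}$. Also
$$R-R_0-\sum_a(R_a-R_0)=-\sum_aR_0V_a(R-R_a)-R_0WR\in\mathcal I .$$
For $g\in C_c^\infty(\mathbb R)$, the Helffer–Sjöstrand formula then gives
$$G_a:=g(H_a)-g(H_0)\in\mathcal I_a,\qquad g(H)-g(H_0)-\sum_aG_a\in\mathcal I .\tag{5}$$

Choose a smooth nondecreasing $\rho$ with $\rho(s)=s$ for $s\le E+1$ and $\rho$ constant for large $s$. Replace $H,H_a,\omega$ by $\rho(H),\rho(H_a),\rho(\omega)$. This does not change the dynamics at energies near $E$. Writing $H_a=\int^\oplus H_a(q)\,dq$, it also does not change the expectation of $\nabla_qH_a(q)$ in an eigenvector with eigenvalue $E$.

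By (5), we still have $H=H_0+\sum V_a+W$ with $V_a\in\mathcal I_a$ and $W\in\mathcal I$. Now $H\in\mathcal A$, and the fibres $\langle y_a\rangle^nV_a(q)\langle y_a\rangle^n$ are compact and smooth in $q$. We form $w_a$ and the $a$-fields with the new $\omega$. They are compactly supported, and unchanged near $\{\omega=E\}$.

Each of $H,H_a,H_0$ has finite propagation speed: there is $c_*$ such that
$$\|1_S(x)e^{-itH}1_{S'}(x)\|=O(r^{-\infty})\quad\text{if }\operatorname{dist}(S,S')\ge r\ge c_*|t| .\tag{6}$$
To see this, delete the blocks of range greater than $\sqrt r$, at a cost $O(r^{-\infty})$. Let $\phi$ be $\min(r,\operatorname{dist}(\cdot,S'))$, made constant on cubes. By Schur's test, conjugation by $e^{\phi/\sqrt r}$ changes the truncated operator by $O(r^{-1/2})$. This gives the bound $C\exp((C|t|-r)/\sqrt r)$.

### 4.2 A Mourre estimate

**Lemma 5.** *For each $a$ there is a vector field $Y_a$ on $\Gamma_K$, bounded with all derivatives, with the following property. For $A=\frac12(Y_a\cdot x+x\cdot Y_a)$, all iterated commutators of $H_a$ with $A$ are bounded, and for some $M$*
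$$i[H_a,A]+M(H_a-E)^2\ge\tfrac14 .$$

*Proof.* Take $Y_a=e(q)\cdot\partial_q+N(q)\,w_a\cdot\partial_k$. The coefficient of $\partial_q$ depends only on $q$, so commutation with $A$ preserves the operators in $\mathcal I_a$ that commute with $q$. Hence the iterated commutators are bounded. With $A_q=\frac12(w_a\cdot y_a+y_a\cdot w_a)$, the fibres of $i[H_a,A]$ are
$$C(q)=e\cdot\nabla_qH_a(q)+N\,i[H_a(q),A_q]=e\cdot\nabla_q\omega+N|w_a|^2+\text{compact}.$$

Fix $q$. By (4) there is $e$ with $e\cdot(\nabla\omega_a(q)-u)=1$ for all $u\in\mathcal V_a(E-\omega_a(q),K-q)$. Thus $e\cdot\nabla_q\omega=1$ where $\omega=E$ and $w_a=0$. For large $N$ we get $Y_a\omega\ge\frac34$ on the compact set $\{k:\omega(q,k)=E\}$. By the virial theorem, $\langle\phi,C(q)\phi\rangle=\|\phi\|^2$ on $\ker(H_a(q)-E)$.

We claim that $C(q)+M(H_a(q)-E)^2\ge\frac12$ for large $M$. Otherwise there are unit vectors $\phi_n$ with $(H_a(q)-E)\phi_n\to0$ and $\langle\phi_n,C(q)\phi_n\rangle<\frac12$. Along a subsequence, $\phi_n=\phi+\psi_n$ with $\phi\in\ker(H_a(q)-E)$ and $\psi_n\to0$ weakly. Compactness gives $(\omega-E)\psi_n\to0$. Hence
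$$\liminf\langle\phi_n,C(q)\phi_n\rangle\ge\|\phi\|^2+\tfrac34(1-\|\phi\|^2),$$
a contradiction.

By continuity the same $e,N,M$ give the bound $\frac14$ near $q$. Outside a compact set of $q$ we have $H_a(q)\ge E+1$, and we take $e=0$, $N=0$. Since $C(q)$ is linear in $(e,N)$, a finite partition of unity in $q$ finishes the proof. ∎

Fix a small open interval $I\ni E$ on which the bracket condition holds and $M(s-E)^2\le\frac18$ for all three $a$. Each $H_a$ is purely absolutely continuous on $I$. Fix real $g,\theta\in C_c^\infty(I)$ with $0\le\theta\le1$ and $\theta g=g$.

We use the following result [HSS, Theorem 1.1]. Suppose all iterated commutators are bounded and a strict Mourre estimate with constant $c$ holds on $I$. Then for $0<\vartheta<c$, uniformly in $s$,
$$\|1(A<s+\vartheta t)\,e^{-itH_a}g(H_a)\,1(A\ge s)\|=O(t^{-\infty}),\qquad t\to+\infty .\tag{7}$$

### 4.3 Outgoing and incoming states

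Let $\operatorname{Op}_h$ be Weyl quantization of symbols $\sigma(p,\xi)$, with $\xi$ corresponding to $hx$. For a function of $\xi$ write $\chi_\tau=\chi(x/\tau)$. Fix a real $\varphi\in C_c^\infty(\{\frac12<|\xi|<2\})$ with $\sum_{n\in\mathbb Z}\varphi(2^{-n}\xi)^2=1$ for $\xi\ne0$.

**Lemma 6.** *There are $\chi\in C_c^\infty(\mathbb R^{2d}\setminus0;[0,1])$ with $\chi\varphi=\varphi$, and symbols $\sigma_a^\pm$, such that the following holds. The symbols are bounded with all derivatives and compactly supported in $\xi$. The operators $B^\pm_{a,r}=\varphi_r\operatorname{Op}_{1/r}(\sigma_a^\pm)$ satisfy $B^+_{a,r}+B^-_{a,r}=\varphi_r$ and, for large $r$,*
$$\|(1-\chi_{r+|t|})e^{-itH_a}g(H_a)B^\pm_{a,r}\|\lesssim(r+|t|)^{-1},\qquad\pm t\ge0 .\tag{8}$$
*If $v$ has bounded support in $x$, then $\|(1-\chi_{1+|t|})e^{-itH_a}g(H_a)v\|\le C_v(1+|t|)^{-1}$.*

*Proof.* We treat $t\ge0$; the other case is symmetric. By (6), the region $|x|\ge C(r+t)$ is negligible. For some $\epsilon_0>0$, so is the region $|x|\le r/4$ when $t\le\epsilon_0r$. Assume from now on that $t\ge\epsilon_0r$.

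Put $\sigma^\pm_a=\tilde\varphi(\xi)F_\pm(Y_a\cdot\xi)$. Here $\tilde\varphi\in C_c^\infty$ satisfies $\tilde\varphi\varphi=\varphi$, and $F_++F_-=1$ with $F_\pm$ smooth and supported in $\{\pm s\ge-\epsilon_0/80\}$.

If $A'\ge-s'$ is bounded and self-adjoint and $s>s'$, then
$$\|1(A\le-s)T\|\le\|AT-TA'\|/(s-s').\tag{9}$$
This follows by integrating the derivative of $1(A\le -s)e^{zA}Te^{-zA'}$ over $z>0$.

Apply (9) with $T=B^+_{a,r}$ and $A'=r\operatorname{Op}_{1/r}(\alpha)$, where $\alpha\ge-\epsilon_0/60$ is a bounded symbol equal to $Y_a\cdot\xi$ on $\operatorname{supp}\sigma_a^+$. Then $AT-TA'=O(1)$, and $A'\ge-t/40$ by Gårding's inequality. Hence $\|1(A\le-t/20)B^+_{a,r}\|\lesssim1/t$.

The same argument, with $-A$ and $h=1/t$, gives $\|1(A\ge t/20)1(|x|\le ct)\|\lesssim1/t$ for small $c$. Now (7), with $s=-t/20$ and $\vartheta=1/10$, shows that the region $|x|\le ct$ contributes $O(1/t)$. This proves (8) for $\chi$ equal to one on a wide enough annulus.

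The last assertion follows in the same way, since $v\in D(A)$. ∎

## 5. Rescattering is small

Put $D_a(t)=e^{-itH_a}-e^{-itH_0}$. Each $a$-field $Y$ generates a unitary flow, whose self-adjoint generator $L=Y\cdot x$ commutes with $H_0$. Define $\Lambda_a\ge1$ by the closed form
$$\|\Lambda_av\|^2=\|v\|^2+\sum_L\|Lv\|^2,$$
where the sum runs over the $a$-fields. The operator $\Lambda_a$ commutes with $H_0$.

Since $L$ differentiates only in $k$, $L^nT$ is bounded for $T\in\mathcal I_a$. Duhamel's formula
$$D_a(t)=-i\int_0^te^{-i(t-s)H_0}V_ae^{-isH_a}ds$$
therefore gives $\|L^nD_a(t)\|\le C_n|t|$. On the other hand, $\|D_a(t)\|\le2$. The inequality $\|Lv\|\le\|L^nv\|^{1/n}\|v\|^{1-1/n}$ yields
$$\|\Lambda_aD_a(t)\|\le C_\epsilon\langle t\rangle^\epsilon\quad\text{for every }\epsilon>0 .\tag{10}$$
No spectral information about the pair has been used.

**Proposition 7.** *For small $\kappa>0$ there is $\gamma\in(0,1)$ such that, for $a\ne b$, $\tau\ge1$ and $|t|\le\kappa\tau$,*
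$$\|D_b(t)\chi_\tau\theta(H_0)v\|\lesssim\tau^{-\gamma}\|\Lambda_av\| .$$

*Proof.* Let $h=1/\tau$, which we may assume small. Let $\Sigma$ be the compact support of $\sigma=\chi(\xi)\theta(\omega(p))$. Then $\chi_\tau\theta(H_0)=\operatorname{Op}_h(\sigma)+O(h)$.

Form a finite list $f_1,\dots,f_n$ of functions of $(p,\xi)$, in this order:

1. the symbols $\ell=Y\cdot\xi$ of the $a$-fields and $b$-fields;
2. their iterated Poisson brackets, up to an index $m$ with $\sum_{j\le m}|f_j|\gtrsim\operatorname{dist}(\xi,\mathbb R\nabla\omega)$ on $\Sigma$;
3. the components of $w_b$;
4. iterated derivatives of these components along $a$-fields, until $f_{m+1},\dots,f_n$ have no common zero on $\Sigma$.

Order the list so that each $f_j$ of type 2 or 4 equals $\{\ell,f_i\}$ for some $\ell$ of type 1 and some $i<j$.

Stage 2 terminates by the bracket condition. For stage 4, suppose $w_b(p)=0$. Then $w_a(p)\ne0$, so some $a$-field is nonzero at $p$. Along its integral curve $w_b$ is analytic, and it is nonconstant by (A1). So some derivative is nonzero, and compactness applies.

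Put $\eta_j=h^{4^{-j}}$, so that $\eta_i\le\eta_j^4$ for $i<j$. Choose $\beta\in C_c^\infty((-2,2);[0,1])$ equal to one on $[-1,1]$. For small $h$,
$$\sigma=\sum_j\sigma_j,\qquad\sigma_j=\sigma\,\bigl(1-\beta(f_j/\eta_j)\bigr)\prod_{i<j}\beta(f_i/\eta_i).$$
These symbols lie in the class $S_{1/4}$, in which each derivative costs $h^{-1/4}$. In this class the product formula and the sharp Gårding inequality hold with errors $O(h^{1/2})$.

*Types 1, 2 and 4.* We claim that, for the operator $L=h^{-1}\operatorname{Op}_h(\ell)$ of one of the fields,
$$\|\operatorname{Op}_h(\sigma_j)v\|\lesssim\eta_j(\|v\|+\|Lv\|).\tag{11}$$
If $f_j=\ell$, this follows from $\operatorname{Op}_h(\sigma_j)=\operatorname{Op}_h(\sigma_j/\ell)\,hL+O(h^{1/2}/\eta_j)$.

If $f_j=\{\ell,f_i\}$, take a fixed cutoff $\zeta\ge0$ equal to one on $\Sigma$, and set
$$\phi=\eta_i\arctan(f_i/\eta_i)\,f_j\,\zeta\in\eta_iS_{1/4}.$$
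Modulo $\eta_iS_{1/4}$, the bracket $\{\ell,\phi\}$ equals
$$\frac{f_j^2\zeta}{1+(f_i/\eta_i)^2}\ \ge\ \tfrac15\eta_j^2\sigma_j^2 .$$
Also $\operatorname{Op}_h\{\ell,\phi\}=\pm i[L,\operatorname{Op}_h\phi]+O(h^{1/2})$. The sharp Gårding inequality gives
$$\eta_j^2\|\operatorname{Op}_h(\sigma_j)v\|^2\lesssim\eta_i\|v\|(\|v\|+\|Lv\|),$$
which proves (11).

If $L$ comes from an $a$-field, (11) gives $\|D_b(t)\operatorname{Op}_h(\sigma_j)v\|\lesssim\eta_j\|\Lambda_av\|$. If it comes from a $b$-field, (10) and (11) give
$$\|D_b(t)\operatorname{Op}_h(\sigma_j)\|=\|\operatorname{Op}_h(\sigma_j)D_b(-t)\|\lesssim\eta_j\tau^\epsilon .$$

*Type 3.* On the support of $\sigma_j$ we have $|w_b|\ge\eta_j$ and $\operatorname{dist}(\xi,\mathbb R\nabla\omega)\lesssim\eta_j^4$. Recall that $|\xi|\gtrsim1$ on $\Sigma$. If $\kappa$ is small and $|s|\le\kappa\tau$, then
$$\xi+hs\nabla\omega=z\nabla\omega+O(\eta_j^4)\quad\text{with }|z|\gtrsim1 .$$
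The $y_b$-component of this vector is $zw_b+O(\eta_j^4)$, which has size at least $c\eta_j$.

By Egorov's theorem, $e^{-isH_0}\operatorname{Op}_h(\sigma_j)$ therefore maps into $\{|y_b|\ge c'\eta_j/h\}$, up to $O(h^\infty)$. So $V_be^{-isH_0}\operatorname{Op}_h(\sigma_j)=O(h^\infty)$. Duhamel's formula gives $D_b(t)\operatorname{Op}_h(\sigma_j)=O(h^\infty)$.

Summing over $j$ proves the proposition with $\gamma=4^{-n}/2$. ∎

## 6. Completeness near a regular energy

Split $\operatorname{supp}\chi_\tau$ into three parts, on each of which two of the $|y_b|$ are at least $c\tau$. Decrease $\kappa$ if necessary. Duhamel's formula and (6), applied on each part, give for $|s|\le\kappa\tau$
$$\Bigl(e^{-isH}-e^{-isH_0}-\sum_bD_b(s)\Bigr)\chi_\tau=O(\tau^{-\infty}),\tag{12}$$
$$D_b(s)\chi_\tau T=O(\tau^{-\infty})\qquad(T\in\mathcal I_a,\ a\ne b).\tag{13}$$

Define the seminorms
$$[v]_{b,\tau}=\sup_{|s|\le\kappa\tau,\ t\in\mathbb R}\|D_b(s)\chi_\tau\theta(H_0)e^{-itH_0}v\| .$$
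The commutators of each $L$ with $\chi_\tau$ and with $B^\pm_{a,r}$ are uniformly bounded. So these operators are uniformly bounded for each of the norms $\|\Lambda_c^{\pm1}\cdot\|$. Proposition 7 and the adjoint of (10) give
$$[v]_{b,\tau}\lesssim\tau^{-\gamma}\|\Lambda_cv\|\quad(c\ne b),\qquad [v]_{b,\tau}\lesssim\tau^\epsilon\|\Lambda_b^{-1}v\| .\tag{14}$$
Put $\delta=\gamma^2/8$.

**Lemma 8.** *Let $r\ge1$, $\|v\|\le C$ and $v(t)=e^{-itH_a}g(H_a)v$. Suppose that, for one choice of sign,*
$$\|(1-\chi_{r+|t|})v(t)\|\le \frac{C}{r+|t|}\quad(\pm t\ge0),\qquad [v]_{b,\tau}\le C\tau^{-\delta}\quad(\tau\ge r,\ b\ne a).$$
*Then $e^{itH}v(t)$ converges as $t\to\pm\infty$, and $\|e^{itH}v(t)-v(0)\|\le C'r^{-\delta}$ for $\pm t\ge0$. The constant $C'$ is independent of $r$ and $v$.*

*Proof.* Take $t\ge0$, $\tau=r+t$ and $0\le s\le\kappa\tau$. We have $v(t)=\theta(H_a)v(t)$ and $\theta(H_a)-\theta(H_0)\in\mathcal I_a$. So (12) and (13) give
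$$\|(e^{-isH}-e^{-isH_a})v(t)\|\lesssim\tau^{-1}+\sum_{b\ne a}[v(t)]_{b,\tau}.$$
Write
$$v(t)=e^{-itH_0}g(H_0)v+e^{-itH_0}G_av+D_a(t)g(H_a)v .$$
The first term has seminorm $\lesssim[v]_{b,\tau}$, since $g(H_0)$ is an integral of free evolutions. The other two have seminorm $\lesssim\tau^{-\gamma/2}$, by (10) and (14). Hence
$$\|e^{i(t+s)H}v(t+s)-e^{itH}v(t)\|\lesssim\tau^{-\delta}.$$
Sum this over $\tau=(1+\kappa)^nr$, $n\ge0$. ∎

If $v$ has bounded support in $x$, Lemma 8 applies with $r=1$, by Lemma 6 and (14). Since $g$ was arbitrary, the limits
$$\mathcal W_a^\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}e^{-itH_a}$$
exist on $\operatorname{Ran}1_I(H_a)$. Their ranges lie in $\mathcal H_{\rm ac}(H)$.

We next split a state at distance $r$ into three parts, each of which feels only one interaction. Let $\mu=r^{\gamma/2}$ and $\Pi_c=1(\Lambda_c\le\mu)$. Set
$$Z_1=\Pi_1,\qquad Z_2=\Pi_2(1-\Pi_1),\qquad Z_3=(1-\Pi_2)(1-\Pi_1),$$
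and $T_{a,r}=g(H_0)Z_a+G_a$. Since $\sum Z_a=1$, (5) shows that $g(H)-\sum_aT_{a,r}$ is a fixed element of $\mathcal I$.

**Lemma 9.** *Let $\|\phi\|\le1$ and $v=B^\pm_{a,r}T_{a,r}\phi$. Then $[v]_{b,\tau}\lesssim\tau^{-\delta}$ for $\tau\ge r$ and $b\ne a$. Moreover $\|(g(H)-g(H_a))v\|\lesssim r^{-\delta}$.*

*Proof.* Fix $b\neq a$. Each of $G_a\phi$ and $Z_a\phi$ is a sum of at most two vectors $\psi$, each satisfying
$$\|\Lambda_c\psi\|\lesssim\mu\ \text{ for some }c\ne b,\qquad\text{or}\qquad\|\Lambda_b^{-1}\psi\|\lesssim\mu^{-1}.$$
For $G_a$, $Z_1$ and $Z_2$, take $c=a$. For $Z_3$ and $b=2$, the second alternative holds. For $Z_3$ and $b=1$, use $Z_3=(1-\Pi_1)-Z_2$.

Both $g(H_0)$ and $B^\pm_{a,r}$ preserve these bounds. So (14) gives $[v]_{b,\tau}\lesssim\tau^\delta r^{-\gamma/2}$. Since $v$ is supported in $|x|\le2r$, we also have $\|\Lambda_av\|\lesssim r$, and so $[v]_{b,\tau}\lesssim\tau^{-\gamma}r$. Use the first bound for $\tau\le r^{2/\gamma}$ and the second otherwise. This proves the first claim, both for $v$ and for $v'=B^\pm_{a,r}g(H_0)Z_a\phi$.

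For the second claim it suffices, by (5), to bound $G_bv$ for $b\ne a$. We have $G_bB^\pm_{a,r}G_a=O(1/r)$, because $|y_a|+|y_b|\gtrsim r$ on the support of $\varphi_r$. Also $v'=\chi_r\theta(H_0)v'+O(1/r)$. Finally, $G_b$ is the integral of $D_b(s)$ against a Schwartz function. Hence $\|G_bv'\|\lesssim[v']_{b,r}+1/r$. ∎

**Proposition 10.** *For either sign, the ranges of the three operators $\mathcal W^\pm_a1_I(H_a)$ span a dense subspace of $1_I(H)\mathcal H_{\rm c}(H)$. The eigenvalues of $H$ in $I$ have finite multiplicity and no accumulation point in $I$.*

*Proof.* By Lemma 9 and $[g(H),\varphi_r]=O(1/r)$,
$$g(H)^2\varphi_r^2=g(H)\varphi_rg(H)\varphi_r+O(1/r)=\sum_{a,\pm}g(H_a)B^\pm_{a,r}T_{a,r}\varphi_r+O(r^{-\delta}).$$
For large $R$, sum over dyadic $r\ge R$ and put
$$Q_a^\pm=g(H_a)\sum_{r\ge R}B^\pm_{a,r}T_{a,r}\varphi_r .$$
The series converges strongly to a bounded operator, because its terms are localized on both sides in dyadic annuli. We obtain
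$$g(H)^2=\mathcal K_R+\sum_a(Q_a^++Q_a^-)+O(R^{-\delta}),\tag{15}$$
where $\mathcal K_R=g(H)^2(1-\sum_{r\ge R}\varphi_r^2)$ is compact. Lemmas 6, 8 and 9 give
$$\sup_{\pm t\ge0}\|(e^{-itH}-e^{-itH_a})Q_a^\pm\|\lesssim R^{-\delta},\qquad\|(\mathcal W_a^\pm-1)Q_a^\pm\|\lesssim R^{-\delta}.\tag{16}$$
Summing (8) over $r$ shows that $\|1(|x|\le R')e^{itH_a}Q_a^-\|\to0$ as $t\to+\infty$, for every $R'$. Hence $(Q_a^-)^*e^{-itH_a}\to0$ strongly.

Let $\psi\in\mathcal H_{\rm c}(H)$ be orthogonal to the ranges of the $\mathcal W_a^+1_I(H_a)$. Then so is its whole orbit. By the RAGE theorem there are $t_n\to+\infty$ such that $\psi_n=e^{-it_nH}\psi$ satisfies $\mathcal K_R\psi_n\to0$. By (16),
$$\langle\psi_n,Q_a^+\psi_n\rangle=O(R^{-\delta}),\qquad \langle\psi_n,Q_a^-\psi_n\rangle=\langle\psi,e^{it_nH_a}Q_a^-\psi_n\rangle+O(R^{-\delta}).$$
The last inner product tends to zero. So (15) gives $\|g(H)\psi\|^2=O(R^{-\delta})$. Since $R$ and $g$ were arbitrary, $1_I(H)\psi=0$. The other sign is symmetric.

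Finally, suppose there are infinitely many orthonormal eigenvectors $\psi_n$ with eigenvalues in $\{g=1\}$. They are orthogonal to $\mathcal H_{\rm ac}(H)$. Then (15) and (16) give $1\le\|\mathcal K_R\psi_n\|+CR^{-\delta}$. This fails if $R$ and then $n$ are large. ∎

## 7. Proof of Theorem 1

For almost every $K$, the intervals $I$ cover the complement of a closed countable set. Proposition 10 therefore gives the assertions about the spectrum of $H(K)$.

We return to the original operators on $L^2(\mathbb X^3)$. For every $R$,
$$1(|x|\le R)e^{-itH_a}\to0\quad\text{strongly as }|t|\to\infty .\tag{17}$$
Indeed, take a product $f\otimes\phi$, where $f$ is the state of particle $a$ and $\hat f\in C_c^\infty(\{\det\omega_a''\ne0\})$. The norm is at most $C_R\|e^{-it\omega_a}f\|_\infty\|\phi\|$, which tends to zero by stationary phase. Such products span a dense subspace.

If $\psi\in\int^\oplus\mathcal H_{\rm pp}(H_a(K))\,dK$, then $\sup_t\|1(|x|>R)e^{-itH_a}\psi\|\to0$ as $R\to\infty$. By (17), $\psi=0$. So $H_a(K)$ has no eigenvalues for almost every $K$, and the countable exceptional set carries none of its spectral measure. Hence the $\mathcal W^\pm_a$ exist on the whole space, and their ranges span a dense subspace of $\mathcal H_{\rm bd}^\perp$.

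It remains to insert two-body scattering. By (A1), the function $\omega_b(k)+\omega_c(P-k)$ is nonconstant for all but countably many $P$. Its critical values form a closed countable set. Away from them, a cutoff of its gradient field gives a Mourre estimate for $H^a(P)$ with compact error. Mourre theory and Kato smoothness [ABG] then give two-body completeness:
$$\operatorname*{s-lim}_{t\to\pm\infty}e^{itH_a}e^{-itH_0}\ \text{ exists and has range }\operatorname{Ran}(1-P_a).\tag{18}$$
By the chain rule, $\Omega_0^\pm$ exists and $\operatorname{Ran}\mathcal W_a^\pm=\operatorname{Ran}\Omega_0^\pm\oplus\operatorname{Ran}\Omega_a^\pm$.

Finally, $e^{-itH_a}P_a\psi$ stays in a bounded region of $y_a$, up to an arbitrarily small error uniform in $t$. For $a\ne b$, bounds on $y_a$ and $y_b$ together bound $x$. So (17) gives $\operatorname{Ran}\Omega_a^\pm\perp\operatorname{Ran}\Omega_b^\pm$. ∎

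## 8. Proof of Theorem 2

**(a)** In this example a light particle bounces forever between two heavy ones that drift apart. For small $\epsilon>0$ take
$$\omega_1=\epsilon\cos2p,\qquad\omega_2=\cos p,\qquad\omega_3=\epsilon^2\cos p .$$
Let $V_3$ cancel all hops between $\{x_1<x_2\}$ and its complement. Let $V_1$ do the same for $\{x_2<x_3\}$, and let $V_2=W=0$. The ordered subspace $\ell^2(\{x_1<x_2<x_3\})$ reduces $H$.

Each interacting $H^a(P)$ is a direct sum of two self-adjoint Toeplitz operators with nonconstant symbol. Such operators are absolutely continuous [Ro]. So no pair has bound states.

In coordinates $(p_1,p_3)$ on $\Gamma_K$, let
$$Y=-\sin(2p_1)\,\partial_{p_1}-\sin(2K-2p_3)\,\partial_{p_3},\qquad A=\tfrac12(Y\cdot x+x\cdot Y).$$
Then
$$Y\omega=2\epsilon\sin^22p_1-2\sin p_2\cos p_2\sin(2p_1+p_2)+O(\epsilon^2).$$
On $\{\omega=0\}$ we have $\cos p_2=-\epsilon\cos2p_1+O(\epsilon^2)$. There
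$$Y\omega=2\epsilon\sin^22p_1+2\epsilon\cos^22p_1+O(\epsilon^2)\ge\epsilon .$$

Each coefficient of $Y$ depends only on its own variable. So the proof of Lemma 5 applies, now without eigenvectors, and gives $i[H_a,A]+MH_a^2\ge\epsilon/2$ for all $a$.

Choose a smooth partition of unity $\sum J_a(x)^2=1$, homogeneous of degree zero for large $x$, with $|y_b|\gtrsim|x|$ there on $\operatorname{supp}J_a$ for $b\ne a$. The commutators of $J_a$ with elements of $\mathcal A$ are compact, and so are the elements of $J_a\mathcal I_b$ for $b\neq a$. Hence
$$i[H(K),A]+MH(K)^2\ge\epsilon/2+\text{compact}.$$
By the virial theorem, $H(K)$ has only finitely many eigenvalues near $0$.

Weyl sequences far from the walls show that its spectrum in the ordered subspace contains $I=(-\frac12,\frac12)$. So for every $K$ it has continuous spectrum in $I$ in that subspace. Choose a nonzero ordered $\psi=1_I(H)\psi$ orthogonal to $\mathcal H_{\rm bd}$.

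The operators $\Omega_0^\pm$ exist by Cook's method. At free energies in $I$ we have $|u_2|>\max(|u_1|,|u_3|)$, so free orbits leave the ordered region in both time directions. Thus $\psi\perp\operatorname{Ran}\Omega_0^\pm$. By (18), whose proof also applies for $d=1$, every $H_a$-orbit is asymptotically free. This proves (a).

**(b)** Group six particles with nearest-neighbour hopping into three pairs. For pair $j$, let $T_j$ be its kinetic energy, and let $P^{(j)}_1$ be the first component of its total momentum. Let $\Pi_j$ project onto the configurations where its two particles coincide; we call such a pair a dimer. With $\omega_j$ as in (a), replace $T_j$ by
$$(1-\Pi_j)T_j(1-\Pi_j)+\Pi_j\,\omega_j(P^{(j)}_1).$$
This change is a finite-range pair interaction.

Add two four-body terms. They act as the two interactions of (a) between dimers lying on a common line parallel to the first axis, and vanish otherwise. The subspace of three dimers on one such line reduces $H$, and there $H$ is the operator of (a). Take the state $\psi$ of (a) in this subspace.

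If $\mathcal C$ splits no pair, the subspace also reduces $H_{\mathcal C}$, and (a) applies. If $\mathcal C$ splits pair $j$, its two particles move freely under $H_{\mathcal C}$, so $\Pi_je^{-itH_{\mathcal C}}\to0$ strongly. Since $e^{-itH}\psi\in\operatorname{Ran}\Pi_j$, the weak limit is again zero. ∎

## References

- [ABG] W. Amrein, A. Boutet de Monvel, V. Georgescu, *$C_0$-Groups, Commutator Methods and Spectral Theory of N-Body Hamiltonians*, Birkhäuser, 1996.
- [BDN] S. Bachmann, W. Dybalski, P. Naaijkens, Lieb–Robinson bounds, Arveson spectrum and Haag–Ruelle scattering theory for gapped quantum spin systems, arXiv:1412.2970.
- [BM] E. Bierstone, P. Milman, Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant, Invent. Math. 128 (1997).
- [BS] M. Breeling, A. Soffer, Three-body dispersive scattering, arXiv:1901.09438.
- [De1] J. Dereziński, The Mourre estimate for dispersive N-body Schrödinger operators, Trans. AMS 317 (1990).
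- [De2] J. Dereziński, Asymptotic completeness of long-range N-body quantum systems, Ann. Math. 138 (1993).
- [EMR] M. Engelmann, J. S. Møller, M. G. Rasmussen, Local spectral deformation, arXiv preprint, 2015.
- [En] V. Enss, Asymptotic completeness for quantum mechanical potential scattering I, Comm. Math. Phys. 61 (1978).
- [Ge] C. Gérard, The Mourre estimate for regular dispersive systems, Ann. Inst. H. Poincaré Phys. Théor. 54 (1991).
- [GL] C. Gérard, I. Łaba, Scattering theory for 3-particle systems in constant magnetic fields: dispersive case, Ann. Inst. Fourier 46 (1996).
- [GN] C. Gérard, F. Nier, The Mourre theory for analytically fibered operators, J. Funct. Anal. 152 (1998).
- [Gr] G. M. Graf, Asymptotic completeness for N-body short-range quantum systems: a new proof, Comm. Math. Phys. 132 (1990).
- [GS] G. M. Graf, D. Schenker, 2-magnon scattering in the Heisenberg model, Ann. Inst. H. Poincaré Phys. Théor. 67 (1997).
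- [Hö] L. Hörmander, Hypoelliptic second order differential equations, Acta Math. 119 (1967).
- [HSS] W. Hunziker, I. M. Sigal, A. Soffer, Minimal escape velocities, Comm. PDE 24 (1999).
- [MM] Sh. S. Mamatov, R. A. Minlos, Spectrum of three-particle clustering operator, Theoret. Math. Phys. 58 (1984).
- [Na] T. Nagano, Linear differential systems with singularities and an application to transitive Lie algebras, J. Math. Soc. Japan 18 (1966).
- [Ro] M. Rosenblum, The absolute continuity of Toeplitz's matrices, Pacific J. Math. 10 (1960).
- [SS] I. M. Sigal, A. Soffer, The N-particle scattering problem: asymptotic completeness for short-range systems, Ann. Math. 126 (1987).
- [SW] A. Soffer, X. Wu, The three-quasi-particle scattering problem: asymptotic completeness for short-range systems, arXiv:2309.10178.
- [Zi] L. Zieliński, Asymptotic completeness for multiparticle dispersive charge transfer models, J. Funct. Anal. 150 (1997).
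- [Zw] M. Zworski, *Semiclassical Analysis*, AMS, 2012.
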